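\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\def\E{\mathbb E}
\def\p{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Arg}{Arg}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\title{Concentration inequalities for linear eigenvalue statistics\\ of Wigner matrices at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an $n\times n$ Wigner matrix with arbitrary sub-Gaussian entries we prove that
\[
\p\Big(\Big|\sum_i f(\lambda_i)-n\int f\,d\rho\Big|\ge t\Big)\le 2\exp\Big(-\frac{ct^2}{\sigma(f)^2+\|f'\|_1^2}\Big)
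\]
for all $n$ and $t$. Here $\rho$ is the semicircle law and $\sigma(f)$ is the $H^{1/2}$ seminorm which appears in the central limit theorem. The bound does not deteriorate when $f$ is rescaled to an arbitrarily short interval. For fixed $f$ and deviations from the mean of size at most $c_fn$, the term $\|f'\|_1$ can be omitted.

We also prove the local semicircle law with Gaussian tails, with no logarithmic corrections and no restriction on the spectral parameter or the deviation. For the eigenvalue counting function we obtain the tail $\exp(-ct^2/\log(2+n/t))$, with a refinement at the edges. For the Gaussian ensembles the corresponding moment estimates can be reversed.

The proofs combine the Hanson--Wright inequality with a martingale along the principal minors. They use no previously known local law.
\end{abstract}

\section{Introduction}

The eigenvalues of a random matrix fluctuate much less than independent points. A sum of a smooth function over $n$ eigenvalues has variance of order one, and the number of eigenvalues in an interval has variance of order $\log n$. It is natural to ask for concentration inequalities in which these variances play the role of the sub-Gaussian coefficient.

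Throughout, a \emph{Wigner matrix} is a Hermitian matrix $H=n^{-1/2}(X_{ij})_{i,j\le n}$, where the variables $X_{ij}$, $i\le j$, are independent and centred, $\E|X_{ij}|^2=1$ for $i\ne j$, and $\E\exp(|X_{ij}|^2/L^2)\le2$. Either all entries are real, or the off-diagonal ones have independent real and imaginary parts of equal variance. The entries need not be identically distributed and may be discrete. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues, let $d\rho=(2\pi)^{-1}\sqrt{(4-x^2)_+}\,dx$, and put
\[
Z_f=\sum_{i=1}^nf(\lambda_i)-n\int f\,d\rho,\qquad
\sigma(f)^2=\sum_{j\ge1}j\Big(\frac2\pi\int_0^\pi f(2\cos\alpha)\cos (j\alpha)\,d\alpha\Big)^2 .
\]
For smooth $f$ the limiting variance of $Z_f$ is $\sigma(f)^2/2$ for the GOE and $\sigma(f)^2/4$ for the GUE \cite{Joh}. For other entry distributions only the weights of the first two terms of the series change \cite{LP}.

One line of research on the tails of $Z_f$ relies on general concentration principles. Guionnet and Zeitouni \cite{GZ} obtained the sub-Gaussian coefficient $\|f'\|_\infty^2$ for entries satisfying a logarithmic Sobolev inequality. Under the same assumption Adamczak and Wolff \cite[Proposition 3.7]{AW} derived from their higher order concentration inequality that
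\begin{equation}\label{eq:AW}
\p(|Z_f-\E Z_f|\ge t)\le2\exp\Big(-c\min\Big(\frac{t^2}{\int f'^2d\rho+n^{-2/3}\|f''\|_\infty^2},\frac{nt}{\|f''\|_\infty}\Big)\Big).
\end{equation}
Interlacing and Azuma's inequality give the coefficient $n\|f'\|_1^2$ for arbitrary independent entries \cite{GL,BCC}. These bounds hold for all $t$, but they lose powers of $n$ when $f$ lives on an interval of length $n^{-\gamma}$.

A second line of research concerns the local semicircle law \cite{ESY,EYY,BGK}, which reaches intervals containing only a few eigenvalues but gives weaker tails. Tao and Vu \cite{TV} bounded the tail of the counting function by $n^C\exp(-ct^c)$, assuming that the third moment of the entries vanishes. Cacciapuoti, Maltsev and Schlein \cite{CMS} and G\"otze, Naumov, Tikhomirov and Timushev \cite{GNTT} proved moment bounds of the right order in $n$ for the Stieltjes transform, with constants growing faster than the Gaussian ones. Bourgade, Lopatto and Zeitouni \cite{BLZ} obtained optimal rigidity at deviations of logarithmic size. Landon and Sosoe \cite{LS} bounded the variance of $Z_f$ by the $H^{1/2+\varepsilon}$ norm, in the bulk and for smooth entries. A local law with Gaussian tails was proved for $\beta$-ensembles by Bourgade, Mody and Pain \cite{BMP}, using the explicit joint density of the particles. As far as we know, no such estimate has been available for Wigner matrices.

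Our main result has the range of validity of the first group of results and the resolution of the second. Here and below $C,c>0$ depend only on $L$.

\begin{theorem}\label{thm:main}
Let $H$ be a Wigner matrix and let $f\colon\R\to\R$ be absolutely continuous with $\|f'\|_1=\int|f'|\,dx<\infty$. Then for all $p\ge2$,
\[
\|Z_f\|_p\le C\sqrt p\,\big(\sigma(f)+\|f'\|_1\big).
\]
Consequently, for all $t>0$,
\[
\p(|Z_f|\ge t)\le2\exp\Big(-\frac{ct^2}{\sigma(f)^2+\|f'\|_1^2}\Big).
\]
\end{theorem}

We now comment on this theorem and state the accompanying results.

\paragraph{1.} By the Dirichlet principle, $\sigma(f)$ is at most a constant times the homogeneous $H^{1/2}(\R)$ seminorm of $f$. This seminorm and $\|f'\|_1$ are invariant under translations and dilations. Hence for a smooth compactly supported $g$, the statistics associated with $f=g((\cdot-x)/\eta)$ are sub-Gaussian uniformly in $n$, $x\in\R$ and $\eta>0$.

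\paragraph{2.} The term $\|f'\|_1$ cannot simply be deleted, since $\sigma(f)=0$ when $f$ vanishes on $[-2,2]$. For a fixed function it is not needed in the window $t\le c_fn$, which is also the window where \eqref{eq:AW} is sub-Gaussian.

\begin{theorem}\label{thm:window}
Let $f$ be as in Theorem \ref{thm:main}, with $0<\sigma(f)<\infty$. There is $c_f>0$, depending only on $f$ and $L$, such that for every Wigner matrix and $0<t\le c_fn$,
\[
\p(|Z_f-\E Z_f|\ge t)\le2\exp\big(-ct^2/\sigma(f)^2\big).
\]
\end{theorem}

The constant $c$ does not depend on $f$, so the coefficient is optimal by the central limit theorem for the Gaussian ensembles. One always has $\sigma(f)^2\le C\int f'^2d\rho$, and the ratio of the two sides can be arbitrarily small.

\paragraph{3.} The first step of the proof is the following local law. Let $s(z)=n^{-1}\Tr(H-z)^{-1}$ and $m(z)=\int(\lambda-z)^{-1}d\rho(\lambda)$.

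\begin{theorem}\label{thm:local}
For every Wigner matrix, every $z$ with $\im z>0$ and every $t>0$,
\[
\p\Big(|s(z)-m(z)|\ge\frac{t}{n\im z}\Big)\le2e^{-ct^2}.
\]
\end{theorem}

\paragraph{4.} Let $F$ be the distribution function of $\rho$ and set
\[
\cN(x)=\#\{i\colon\lambda_i\le x\}-nF(x),\qquad n_x=n\min(F(x),1-F(x)).
\]
For the counting function we get estimates which are two-sided in the Gaussian case.

\begin{theorem}\label{thm:count}
For every Wigner matrix, $x\in\R$ and $p\ge2$,
\begin{equation}\label{eq:count}
\|\cN(x)\|_p\le C\sqrt{p\log\big(2+n_x/\sqrt p\big)}.
\end{equation}
Consequently, for all $t>0$,
\[
\p(|\cN(x)|\ge t)\le2\exp\Big(-\frac{ct^2}{\log(2+n_x/t)}\Big).
\]
For the GOE and the GUE, \eqref{eq:count} can be reversed up to a constant whenever $2\le p\le cn_x^2$.
\end{theorem}

Thus a single inequality covers the typical fluctuations $t\sim\sqrt{\log n}$, the large deviations $t\sim n$ of speed $n^2$, and the whole range between them. Consequences for individual eigenvalues are given in Corollary \ref{cor:rigidity}.

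\paragraph{5.} Two limitations should be mentioned. We treat only functions of bounded variation, whereas \eqref{eq:AW} allows quadratic growth. Also, for rapidly oscillating $f$ the term $\|f'\|_1$ exceeds $\sigma(f)$, and we do not claim that Theorem \ref{thm:main} is optimal for such functions.

\paragraph{6.} We reveal $H$ one column at a time and move the spectral parameter so that the trace of the resolvent becomes an approximate martingale. Its increments are quadratic forms in the new column. Revealing columns is a classical device (see e.g. \cite{GL,BCC}), and the Gaussian fluctuations of the minors were described in \cite{Bor,ES}. The idea of moving the spectral parameter along characteristics comes from the analysis of Dyson Brownian motion and related flows \cite{Pas,HL,SW,Bou}. Here the size of the minor serves as time, so no Gaussian component and no comparison with another ensemble are needed. Logarithmic losses are avoided by bounding the probability of a deviation of size $u$ through the probabilities of deviations of sizes $2u,4u,\dots$ for smaller matrices.

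\bigskip
Section \ref{sec:notation} fixes the notation. Theorem \ref{thm:local} is proved in Section \ref{sec:local}. In Section \ref{sec:mart} we approximate the smoothed counting function by a martingale, and in Section \ref{sec:proofs} we deduce the other theorems. The Appendix contains the inequalities for quadratic forms and martingales which we use.

\section{Notation}\label{sec:notation}

\paragraph{Constants} The constants $C,c$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $L$ and may change from line to line.

\paragraph{Stieltjes transforms} The function $m$ maps the upper half-plane $\C_+$ conformally onto the upper half of the unit disc, with inverse $z=-1/m-m$. We set
\[
\xi(z)=n\im z\,(s(z)-m(z)),\qquad N(z)=n\im z\,\im m(z).
\]
The Stieltjes transform $S$ of a finite positive measure satisfies
\begin{equation}\label{eq:st}
\im\zeta\,|S'(\zeta)|\le\im S(\zeta),\qquad(\im\zeta)^2|S''(\zeta)|\le2\im S(\zeta),
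\end{equation}
and $\im\zeta\im S(\zeta)$ increases along vertical lines. In particular $N(x+i\eta)$ increases from $0$ to $n$ as $\eta$ runs over $(0,\infty)$.

\paragraph{Minors} Let $H_k$ be the upper left $k\times k$ block of $H$ and let $h_k=(H_{ik})_{i<k}$. We write $\E_k$ for the conditional expectation given $H_k$. Put $\tau_k=k/n$ and
\[
G_k(\zeta)=(H_k-\zeta)^{-1},\quad s_k=n^{-1}\Tr G_k,\quad m_k(\zeta)=\sqrt{\tau_k}\,m(\zeta/\sqrt{\tau_k}),\quad\Delta_k=s_{k-1}-m_k,
\]
with $s_0=0$. The matrix $H_k/\sqrt{\tau_k}$ is a Wigner matrix of size $k$. Its functions $\xi$ and $N$, evaluated at $\zeta/\sqrt{\tau_k}$, are $\xi_k(\zeta):=n\im\zeta\,(s_k-m_k)(\zeta)$ and $n\im\zeta\im m_k(\zeta)$. By the Schur complement formula,
\begin{equation}\label{eq:schur}
n(s_k-s_{k-1})(\zeta)=\frac{1+h_k^*G_{k-1}(\zeta)^2h_k}{H_{kk}-\zeta-h_k^*G_{k-1}(\zeta)h_k},
\end{equation}
and the denominator equals $\det(H_k-\zeta)/\det(H_{k-1}-\zeta)$. Its imaginary part is $-\im\zeta\,(1+|G_{k-1}h_k|^2)$, so \eqref{eq:schur} has modulus at most $1/\im\zeta$. Hence
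\begin{equation}\label{eq:inter}
n\im\zeta\,|\Delta_k(\zeta)|\le|\xi_k(\zeta)|+1.
\end{equation}

\paragraph{Characteristics} Fix $z\in\C_+$ with $N=N(z)\ge8$. Write $m=m(z)$, $\mu=|m|$, $\theta=\im m$ and $\omega=\theta/\mu$. For $0\le k\le n$ define
\begin{gather*}
z_k=-1/m-\tau_km,\qquad\eta_k=\im z_k,\qquad q_k=1-\tau_km^2,\qquad r_k=1-\tau_k\mu^2,\\
N_k=n\eta_k\theta,\qquad a_k=\frac{\mu^2}{nr_k},\qquad b_k=\frac{\mu}{n\eta_k}.
\end{gather*}
Then $z_n=z$ and $N_n=N$. For $k\ge1$ we have $m_k(z_k)=\tau_km$ and $1+m_k'(z_k)=1/q_k$. Direct computation gives
\begin{equation}\label{eq:rel}
\eta_k=\frac{\omega r_k}\mu,\quad\frac\theta{\eta_k}=na_k,\quad N_k=n\omega^2r_k,\quad a_kN_k=\theta^2,\quad b_k=\frac{a_k}\omega\le\frac1{N_k},\quad b_k^2\le\frac{a_k}{N_k}.
\end{equation}
Moreover $|q_k|^2=r_k^2+4\tau_k\theta^2$, so $|q_k|\asymp r_k+\omega$. Since $a_k=(r_{k-1}-r_k)/r_k\le1/8$, comparison with an integral shows that for fixed $\gamma>0$ and all $A\ge1$,
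\begin{equation}\label{eq:sum}
\sum_{k=1}^na_k(N/N_k)^\gamma\le C_\gamma,\qquad\sum_{k\colon A\le N_k/N\le4A}a_k\le C.
\end{equation}
Finally $|z_k-z_{k-1}|=b_k\eta_k\le\eta_k/8$. Thus $|\lambda-\zeta|\asymp|\lambda-z_k|$ for all real $\lambda$ and all $\zeta$ in the segment $[z_{k-1},z_k]$.

\paragraph{Adding one column} A function $Y$ of $H_k$ is \emph{of type} $(v,b)$ if
\[
(\E_{k-1}|Y|^l)^{1/l}\le\sqrt{lv}+lb\qquad\text{for all }l\ge2,
\]
where $v,b$ may depend on $H_{k-1}$. With $G=G_{k-1}(z_k)$, put
\[
y_k=m\Delta_k(z_k),\qquad U_k=m\big(h_k^*Gh_k-n^{-1}\Tr G-H_{kk}\big),\qquad\beta_k=\frac{|\Delta_k(z_k)|+\eta_k|\Delta_k'(z_k)|}\theta .
\]
The variables $y_k,\beta_k$ depend only on $H_{k-1}$, we have $\E_{k-1}U_k=0$, and
\begin{equation}\label{eq:den}
H_{kk}-z_k-h_k^*Gh_k=m^{-1}(1-y_k-U_k).
\end{equation}
Since $n^{-1}\Tr|G|^2=\im s_{k-1}(z_k)/\eta_k\le(1+\beta_k)na_k$, the Hanson--Wright inequality (Lemma \ref{lem:HW}) shows that
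\begin{equation}\label{eq:U}
U_k\text{ is of type }\big(C(1+\beta_k)a_k,\,Cb_k\big).
\end{equation}

\section{A local semicircle law with Gaussian tails}\label{sec:local}

In this section we prove Theorem \ref{thm:local}. We first assume that $N=N(z)$ exceeds a large absolute constant. Define
\[
\delta_k=s_k(z_k)-\tau_km,\qquad\Xi_k=nq_k\delta_k,\qquad w_k=\frac{|q_k|}{\eta_k},\qquad\chi_k=\frac\omega{r_k+\omega},\qquad g_k=\chi_k+\sqrt{\beta_k}.
\]
Note that $\Xi_0=0$ and $\omega\le2\chi_k$. Since $w_k\asymp\mu(1/r_k+1/\omega)=\mu/(r_k\chi_k)$, we get from \eqref{eq:sum} that
\begin{equation}\label{eq:w}
w_k\le Cw_n,\qquad\sum_kw_ka_k\chi_k\le Cw_n.
\end{equation}
Let $\mathcal A_k$ be the event that $|\delta_j|\le\theta/8$ for all $j<k$.

\subsection{One step of the evolution}

\begin{lemma}\label{lem:step}
On $\mathcal A_k$ we have $\beta_k\le3$ and
\[
\Xi_k-\Xi_{k-1}=\frac{q_k}{\eta_k}K_k+O\Big(w_kY_k+w_ka_kg_k+a_k\sqrt{\beta_k}\,|\Xi_{k-1}|\Big).
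\]
Here $K_k$ is of type $(Ca_kg_k^2,Cb_k)$ with $\E_{k-1}K_k=0$, and $Y_k\ge0$ is of type $(0,Cb_k)$ with $\E_{k-1}Y_k\le Ca_kg_k$.
\end{lemma}

\begin{proof}
We drop the index $k$. Thus $G=G_{k-1}(z_k)$, and $\Delta,\Delta'$ and $s'=s_{k-1}'$ are evaluated at $z_k$.

On $\mathcal A_k$ we have $n^{-1}\Tr|G_{k-1}(\zeta)|^2\le C\theta/\eta$ at $\zeta=z_{k-1}$, and hence on $[z_{k-1},z_k]$. Therefore
\begin{equation}\label{eq:close}
|\Delta-\delta_{k-1}|\le\frac\mu n\Big(1+\frac{C\theta}\eta\Big)\le\frac{C\mu}{nr}\le\frac{C\theta}N .
\end{equation}
For large $N$ this gives $|\Delta|\le\theta/4$ and $|y|\le1/4$. By \eqref{eq:st} we also get $\beta\le3$.

Next we use the identity $2\eta^3n^{-1}\Tr|G|^4=\im s_{k-1}(z_k)-\eta\re s'$. If $s_{k-1}$ is replaced by $m_k$, the right-hand side changes by at most $\theta\beta$ and becomes
\[
\eta\Big(\frac1r-\re\frac1q\Big)=\eta\,\frac{2\tau\theta^2(2-r)}{r|q|^2}\le C\theta\chi^2 .
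\]
Together with the Cauchy--Schwarz inequality this gives
\begin{equation}\label{eq:G4}
n^{-1}\Tr|G|^4\le C\theta g^2/\eta^3,\qquad n^{-1}\Tr|G|^3\le C\theta g/\eta^2.
\end{equation}

Put $B=\eta m(1+s')$ and $V=\eta m(h^*G^2h-s')$. Then $|B|\le C\omega$. By \eqref{eq:G4} and Lemma \ref{lem:HW}, $V$ is conditionally centred, of type $(Cag^2,Cb)$, and $\E_{k-1}|V|^2\le Cag^2$. By \eqref{eq:schur} and \eqref{eq:den},
\[
I:=n\eta\,(s_k-s_{k-1})(z_k)=\frac{B+V}{1-y-U},\qquad|I|\le1.
\]
Since $z_k-z_{k-1}=-m/n$, Taylor's formula and \eqref{eq:G4} give
\[
n\big(s_{k-1}(z_k)-s_{k-1}(z_{k-1})\big)=-ms'+O(ag/\eta).
\]
Writing $J=I-B$, we obtain
\begin{equation}\label{eq:J}
n(\delta_k-\delta_{k-1})=\frac{J+O(ag)}\eta,\qquad J=V+BU+By+(y+U)J .
\end{equation}

Set $K=V+BU$, which has the required type by \eqref{eq:U}, and let
\[
\Theta=\min(1,|V|+\omega|U|+|U|^2),\qquad Y=(|U|+|V|)\Theta .
\]
We always have $|J|\le C$. If $|U|\le1/4$, then \eqref{eq:J} gives $|J|\le2(|V|+|B||U|+|B||y|)$. In all cases, therefore, $|J|\le C(\Theta+\omega|y|)$. Moreover $\Theta\le2\min(1,|U|+|V|)$, so $|y|\Theta\le|y|^2+2Y$. Considering $|U|\le1$ and $|U|>1$ separately, we also get $\omega|y||U|\le|y|^2+Y$. It follows that
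\begin{equation}\label{eq:nonlin}
|(y+U)J|\le C(|y|^2+Y).
\end{equation}
By Lemma \ref{lem:min} and $a\le b$, the variable $Y$ is of type $(0,Cb)$. By the Cauchy--Schwarz inequality and $a\le\omega^2$,
\[
\E_{k-1}Y\le C\sqrt a\,\big(\sqrt a\,g+\omega\sqrt a+a\big)\le Cag .
\]

It remains to treat the term $By$. We have
\[
\Xi_k-\Xi_{k-1}=qn(\delta_k-\delta_{k-1})-m^2\delta_{k-1},\qquad\frac{qBy}\eta=m^2\Delta+qm^2\Delta\Delta' .
\]
The linear terms cancel up to $m^2(\Delta-\delta_{k-1})=O(\mu a)=O(wa\chi)$, by \eqref{eq:close}. The quadratic terms satisfy, again by \eqref{eq:close},
\[
w|y|^2+|qm^2\Delta\Delta'|\le w\mu^2\theta\beta|\Delta|\le a\beta\,n|q||\Delta|\le Ca\beta\,(|\Xi_{k-1}|+w).
\]
As $\beta\le C\sqrt\beta$, the lemma follows from \eqref{eq:J} and \eqref{eq:nonlin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Fix an integer $n_0$. Let $\phi(u)$ be the supremum of $\p(|\xi(z)|>u)$ over all Wigner matrices of size at most $n_0$ with the given $L$, and all $z$ with $N(z)\ge8u$. The function $\phi$ is nonincreasing. For $u\ge n_0/8$ there are no such $z$, and we set $\phi(u)=0$. We will prove that
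\begin{equation}\label{eq:rec}
\phi(u)\le e^{-cu^2}+C\sum_{j\ge1}\phi(2^ju)\qquad\text{for }u\ge u_0,
\end{equation}
with $u_0,c,C$ independent of $n_0$. Fix a matrix and a point $z$ with $N\ge8u$, and put
\[
\mathcal E_j=\sum_{k\le j}a_k\sqrt{\beta_k}\,\mathbf 1_{\mathcal A_k}.
\]
Note that $\mathcal E_j$ depends only on $H_{j-1}$.

\paragraph{Step 1.} We show that for a suitable constant $C_0$,
\begin{equation}\label{eq:E}
\p(\mathcal E_n>C_0)\le C\sum_{j\ge1}\phi(2^ju).
\end{equation}
Let $\ell_k=N_k/N$. Since $\beta_k\le3$ on $\mathcal A_k$, the indices with $\tau_k<1/2$ or $\ell_k<256$ contribute $O(1)$ to $\mathcal E_n$.

For any other index $k$ put $\zeta_k=z_k+i\ell_k^{-1/4}\eta_k$. Let $\mathcal B_k$ be the event that $|\xi_k(\zeta)|>N\ell_k^{1/2}$ for $\zeta=z_k$ or for $\zeta=\zeta_k$. At both points
\[
n\im\zeta\im m_k(\zeta)\ge\tau_kN_k\ge8N\ell_k^{1/2}.
\]
So the definition of $\phi$, applied to $H_k/\sqrt{\tau_k}$, gives $\p(\mathcal B_k)\le2\phi(N\ell_k^{1/2})\le2\phi(u\ell_k^{1/2})$.

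Outside $\mathcal B_k$, \eqref{eq:inter} gives $|\Delta_k|\le2\theta\ell_k^{-1/2}$ at both points. On $\mathcal A_k$ we have $|\Delta_k''|\le C\theta/\eta_k^2$ on the segment joining them. Taylor's formula then yields $\eta_k|\Delta_k'(z_k)|\le C\theta\ell_k^{-1/4}$. Thus $\beta_k\le C\ell_k^{-1/4}$ on $\mathcal A_k\setminus\mathcal B_k$, and by \eqref{eq:sum},
\[
\mathcal E_n\le C+2\sum_ka_k\mathbf 1_{\mathcal B_k},
\]
where the sum runs over the indices under consideration. Markov's inequality and the second part of \eqref{eq:sum} give \eqref{eq:E}.

\paragraph{Step 2.} Call $k$ \emph{admissible} if $\mathcal A_k$ holds and $\mathcal E_k\le C_0$. This property depends only on $H_{k-1}$, and the admissible indices form an initial segment of $\{1,\dots,n\}$. By \eqref{eq:w}, the sum of $w_ka_kg_k$ over admissible $k$ is at most $Cw_n$. Define
\[
M^*=\frac1{w_n}\max_j\Big|\sum_{k\le j}\frac{q_k}{\eta_k}K_k\Big|+\frac1{w_n}\max_j\Big|\sum_{k\le j}w_k(Y_k-\E_{k-1}Y_k)\Big|,
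\]
where only admissible $k$ are included in the sums. For these indices $\sum(w_k/w_n)^2a_kg_k^2\le C$. Also $\sum b_k^2\le C/N$ and $b_k\le1/N$. Hence Lemma \ref{lem:mart} gives
\begin{equation}\label{eq:Mstar}
\|M^*\|_p\le C(\sqrt p+p/N).
\end{equation}
Summing the estimates of Lemma \ref{lem:step}, we get for admissible $j$,
\[
|\Xi_j|\le Cw_n(1+M^*)+C\sum_{k\le j}a_k\sqrt{\beta_k}\,|\Xi_{k-1}|.
\]
Since $\mathcal E_j\le C_0$, the discrete Gronwall inequality gives $|\Xi_j|\le Cw_n(1+M^*)$. As $|q_j|\ge c|q_n|$, there is a constant $C_1$ such that
\[
n\eta_n|\delta_j|\le C_1(1+M^*)\qquad\text{for all admissible }j.
\]

Suppose that $\mathcal E_n\le C_0$ and $C_1(1+M^*)\le u$. Then every admissible $j$ satisfies $|\delta_j|\le u\theta/N\le\theta/8$, so $j+1$ is admissible as well. By induction $n$ is admissible, and $|\xi(z)|=n\eta_n|\delta_n|\le u$. For $u_0\le u\le N$, \eqref{eq:Mstar} with $p=cu^2$ shows that $\p(C_1(1+M^*)>u)\le e^{-cu^2}$. Together with \eqref{eq:E} this proves \eqref{eq:rec}.

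\paragraph{Step 3.} Increase $u_0$ so that $2C\sum_{j\ge1}e^{-c4^ju^2}\le e^{-cu^2}$ for $u\ge u_0$. By \eqref{eq:rec}, if $\phi(u')\le2e^{-cu'^2}$ for all $u'\ge2u$, then the same bound holds at $u$. Since $\phi$ vanishes for large $u$, downward induction gives $\phi(u)\le2e^{-cu^2}$ for all $u\ge u_0$, uniformly in $n_0$.

Finally we remove the condition $N(z)\ge8u$. If $u\ge n/16$, then $|\xi(z)|\le2n\le32u$. Otherwise let $z=x+i\eta$ with $N(z)<8u$, and choose $z'=x+i\eta'$ with $\eta'>\eta$ and $N(z')=8u$. On the event $|\xi(z')|\le u$ we have $n\eta'\im s(z')\le9u$. By \eqref{eq:st} and monotonicity,
\[
n|(s-m)'(x+iy)|\le17u/y^2\qquad\text{for }\eta\le y\le\eta'.
\]
Integration gives $|\xi(z)|\le18u$. Thus $\p(|\xi(z)|>32u)\le2e^{-cu^2}$ for all $z\in\C_+$ and $u\ge u_0$. The theorem follows after adjusting $c$. \qed

\section{Martingale approximation of the counting function}\label{sec:mart}

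The smoothed counting function and its approximating martingale are
\[
D(z)=\sum_i\Arg(\lambda_i-z)-n\int\Arg(\lambda-z)\,d\rho(\lambda),\qquad M(z)=-\sum_{k=1}^n\im U_k .
\]
Here $\Arg$ and $\log$ denote principal branches. Theorem \ref{thm:local} for the minors, \eqref{eq:inter} and Cauchy's formula show that for all $\zeta\in\C_+$ and $l\ge2$,
\begin{equation}\label{eq:Delta}
\|\Delta_k(\zeta)\|_l\le\frac{C\sqrt l}{n\im\zeta},\qquad\|\Delta_k'(\zeta)\|_l\le\frac{C\sqrt l}{n(\im\zeta)^2},\qquad\|\beta_k\|_l\le\frac{C\sqrt l}{N_k}.
\end{equation}

\subsection{The approximation at one point}

\begin{lemma}\label{lem:diag}
Let $G=G_{k-1}(z_k)$ and $i<k$. If $2\le p\le N_k$, then $\|G_{ii}^2-m^2\|_p\le C\sqrt{p/N_k}$.
\end{lemma}

\begin{proof}
For $A\ge1$ let $\zeta=\re z_k+iA\eta_k$ and $\tilde m=m_k(\zeta)/\tau_k$, so that $\zeta=-1/\tilde m-\tau_k\tilde m$. The level curves of $|m_k|$ are confocal ellipses, so $|\tilde m|\le\mu\le1$. Also $|\tilde m|\le1/\im\zeta$.

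Let $\tilde G$ be the resolvent at $\zeta$ of $H_{k-1}$ with row and column $i$ removed, and let $\tilde h$ be the removed column without its diagonal entry. Then
\[
G_{k-1}(\zeta)_{ii}=\frac{\tilde m}{1-w},\qquad w=\tilde m\big(\tilde h^*\tilde G\tilde h-H_{ii}-\tau_k\tilde m\big).
\]
As in \eqref{eq:schur}, $|\Tr\tilde G-ns_{k-1}(\zeta)|\le1/\im\zeta$. Hence \eqref{eq:Delta} and Lemma \ref{lem:HW} give
\[
\|w\|_l\le C\sqrt{l/(nA\eta_k)}\qquad\text{for }2\le l\le3nA\eta_k .
\]
In particular $\p(|G_{k-1}(\zeta)_{ii}|>2)\le C\exp(-cAn\eta_k)$. Integrating the first inequality of \eqref{eq:st} along the vertical line gives $|G_{ii}|\le A|G_{k-1}(\zeta)_{ii}|$. Thus $\p(|G_{ii}|>2A)\le C\exp(-cAn\eta_k)$ for all $A\ge1$. As $p\le N_k\le n\eta_k$, it follows that $\|G_{ii}\|_{3p}\le C$. For $A=1$ we have $G_{ii}^2-m^2=wG_{ii}(G_{ii}+m)$, and H\"older's inequality ends the proof.
\end{proof}

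\begin{prop}\label{prop:approx}
There is a deterministic continuous function $R$ on $\{z\colon N(z)\ge8\}$, with $|R|\le C$, such that for $p\ge2$ and $N=N(z)\ge8\sqrt p$,
\[
\|D(z)-M(z)-R(z)\|_p\le Cp^{3/4}N^{-1/2}.
\]
\end{prop}

\begin{proof}
Put $\varepsilon_k=p^{3/4}N_k^{-1/2}$. By \eqref{eq:sum} we have $\sum a_k\varepsilon_k\le C\varepsilon_n$. We may therefore discard any term, indexed by $k$, whose $L^p$ norm is $O(a_k\varepsilon_k)$; we call such terms negligible. By \eqref{eq:Delta}, $\|1+\beta_k\|_{2p}\le C$.

Let $\Lambda_k(\zeta)=\Tr\log(H_k-\zeta)$ and $\Lambda_0=0$. The difference $\Lambda_k-\Lambda_{k-1}$ is the principal logarithm of the denominator in \eqref{eq:schur}, as one sees by letting $\zeta\to i\infty$. This denominator and $1/m$ both lie in the lower half-plane, so \eqref{eq:den} gives
\[
\Lambda_k(z_k)-\Lambda_{k-1}(z_k)=-\log m+\log(1-y_k-U_k).
\]
Since $\Lambda_{k-1}'=-ns_{k-1}$, Taylor's formula at $z_k$ and \eqref{eq:st} give
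\[
\Lambda_{k-1}(z_k)-\Lambda_{k-1}(z_{k-1})=\tau_km^2+y_k+\frac{m^2}{2n}s_{k-1}'(z_k)+O\big((1+\beta_k)a_kb_k\big).
\]
The last term is negligible. We sum over $k$, using $\sum\tau_k=(n+1)/2$ and $\int\log(\lambda-z)\,d\rho=-\log m+m^2/2$. Up to negligible terms,
\begin{equation}\label{eq:Dsum}
D(z)=\frac12\im m^2+\sum_k\Big(\Arg(1-y_k-U_k)+\im y_k+\im\frac{m^2s_{k-1}'(z_k)}{2n}\Big).
\end{equation}

Let $\tilde U_k=U_k\mathbf 1_{\{|U_k|\le1\}}$ and $A_k=N_k^{1/2}p^{-1/4}\ge1$. We claim that
\begin{equation}\label{eq:arg}
\Arg(1-y_k-U_k)+\im y_k=-\im U_k-\tfrac12\im\tilde U_k^2+O\big(A_k|y_k|^2+Q_k\big),
\end{equation}
where $Q_k=A_k^{-1}|\tilde U_k|^2+\min(|U_k|,|U_k|^3)$. If $|y_k|,|U_k|\le1$, this follows from $\Arg(1-w)=-\im(w+w^2/2)+O(|w|^3)$ and $2|y_kU_k|\le A_k|y_k|^2+A_k^{-1}|U_k|^2$. In the other cases it follows from $|\Arg|\le\pi$.

The term $A_k|y_k|^2\le A_ka_kN_k\beta_k^2$ is negligible by \eqref{eq:Delta}. Both $|\tilde U_k|^2$ and $Q_k$ are at most $2\min(|U_k|,|U_k|^2)$. By \eqref{eq:U} and Lemma \ref{lem:min} they are of type $(0,C(1+\beta_k)b_k)$. So Lemma \ref{lem:mart} allows us to replace $\tilde U_k^2$ and $Q_k$ by their conditional expectations, at a total cost of
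\[
C\big(\sqrt{p/N}+p/N\big)\le C\varepsilon_n .
\]
By \eqref{eq:U} and \eqref{eq:rel},
\[
\E_{k-1}Q_k+|\E_{k-1}(U_k^2-\tilde U_k^2)|\le C(1+\beta_k)^{3/2}a_k\big(A_k^{-1}+a_k^{1/2}\big),
\]
and this is negligible.

It remains to compute $\E_{k-1}U_k^2$. Let $\varsigma=2$ in the real case, $\varsigma=1$ in the complex case, and $\kappa_{ik}=\E|X_{ik}|^4-1-\varsigma$. With $G=G_{k-1}(z_k)$,
\[
\E_{k-1}U_k^2=\frac{m^2}n\Big(\E X_{kk}^2+\varsigma s_{k-1}'(z_k)+\frac1n\sum_{i<k}\kappa_{ik}G_{ii}^2\Big).
\]
Here and in \eqref{eq:Dsum}, replacing $s_{k-1}'(z_k)$ by $m_k'(z_k)=1/q_k-1$ costs $O(a_k\beta_k)$, which is negligible. Replacing $G_{ii}^2$ by $m^2$ also has a negligible cost. For $p\le N_k$ this is Lemma \ref{lem:diag}. For $p>N_k$ we have $\varepsilon_k\ge1$, and the cost is at most $C\mu^2n^{-1}(1+n^{-1}\Tr|G|^2)\le C(1+\beta_k)a_k$.

We have thus proved the estimate with
\[
R(z)=\im\bigg(\frac{m^2}2+\frac{m^2}{2n}\sum_k\Big((1-\varsigma)\Big(\frac1{q_k}-1\Big)-\E X_{kk}^2-\frac{m^2}n\sum_{i<k}\kappa_{ik}\Big)\bigg).
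\]
This function is bounded, because $m^2/(nq_k)=\log q_{k-1}-\log q_k+O(a_k^2)$ and $\re q_k>0$.
\end{proof}

\subsection{Averages over several points}

For a finite real measure $\nu$ on $\C_+$, with total variation $\|\nu\|$, define
\[
\hat\nu_j=\int\im m(z)^j\,d\nu(z),\qquad\cV(\nu)=\sum_{j\ge1}\frac{\hat\nu_j^2}j .
\]
The function $\cV^{1/2}$ is a seminorm. For the unit mass $\delta_z$ at $z$,
\begin{equation}\label{eq:Vpoint}
\cV(\delta_z)=\frac12\log\frac{|1-m(z)^2|}{1-|m(z)|^2}.
\end{equation}

\begin{prop}\label{prop:avg}
Let $p\ge2$ and $N_*\ge8\sqrt p$. If $\nu$ is compactly supported in $\{z\colon N(z)\ge N_*\}$, then
\[
\Big\|\int(D-R)\,d\nu\Big\|_p\le C\sqrt{p\,\cV(\nu)}+Cp^{3/4}N_*^{-1/2}\|\nu\| .
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:approx} it is enough to estimate $\int M\,d\nu$. Each point $z$ has its own characteristic, so $m,z_k,a_k,b_k$ are now functions of $z$. We have $\int M\,d\nu=\sum_kd_k$, where
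\[
d_k=\hat\nu_1H_{kk}-\big(h_k^*T_kh_k-n^{-1}\Tr T_k\big),\qquad T_k=\int\frac{mG_{k-1}(z_k)-\bar mG_{k-1}(\bar z_k)}{2i}\,d\nu .
\]
By Lemma \ref{lem:HW}, $d_k$ is of type $(Cv_k,C\bar b_k)$, where
\[
v_k=n^{-1}\hat\nu_1^2+n^{-2}\Tr T_k^2,\qquad\bar b_k=\int b_k\,d|\nu| .
\]
By \eqref{eq:rel}, \eqref{eq:sum} and Minkowski's inequality, $\bar b_k\le\|\nu\|/N_*$ and $\sum\bar b_k^2\le C\|\nu\|^2/N_*$.

Let $\zeta=-1/u-\tau_ku$ and $\zeta'=-1/u'-\tau_ku'$, where $u,u'$ are nonreal points of the unit disc. The resolvent identity gives
\[
\frac{uu'}n\Tr G_{k-1}(\zeta)G_{k-1}(\zeta')=\sum_{j\ge2}\tau_k^{j-1}(uu')^j+uu'\,\frac{\Delta_k(\zeta)-\Delta_k(\zeta')}{\zeta-\zeta'} .
\]
The last quotient has $L^l$ norm at most $C\sqrt l/(n|\im\zeta||\im\zeta'|)$. For points in opposite half-planes this follows from the first bound in \eqref{eq:Delta}. For points in the same half-plane it follows by integrating the second bound along $[\zeta,\zeta']$. Expanding $\Tr T_k^2$, we conclude that
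\[
\Big\|v_k-\frac1n\sum_{j\ge1}\tau_k^{j-1}\hat\nu_j^2\Big\|_l\le C\sqrt l\,\bar b_k^2 .
\]
Now $0\le n^{-1}\sum_k\tau_k^{j-1}-1/j\le1/n$. Also $n^{-1}\sum_j\hat\nu_j^2\le(\int\sqrt{a_n}\,d|\nu|)^2\le\|\nu\|^2/N_*$. Hence for all $l\ge2$,
\begin{equation}\label{eq:var}
\Big\|\sum_kv_k-\cV(\nu)\Big\|_l\le\frac{C\sqrt l\,\|\nu\|^2}{N_*}.
\end{equation}
The proposition follows from \eqref{eq:var} and Lemma \ref{lem:mart}.
\end{proof}

\section{Estimates for linear statistics and the counting function}\label{sec:proofs}

Fix $p\ge2$ and let $\epsilon=(8\sqrt p/n)^{1/3}$. If $\epsilon>1/2$, the moment bounds in Theorems \ref{thm:main} and \ref{thm:count} follow from $|\cN(x)|\le n$ and $|Z_f|\le n\|f'\|_1$. So assume that $\epsilon\le1/2$, and put
\[
r(\alpha)=\frac{\epsilon^3}{\max(\sin^2\alpha,\epsilon^2)},\qquad\mu(\alpha)=\sqrt{1-r(\alpha)} .
\]
For $x=-2\cos\alpha$ with $0<\alpha<\pi$, define $z_x\in\C_+$ by $m(z_x)=\mu(\alpha)e^{i\alpha}$. Let $I$ be the interval of those $x$ for which $\sin\alpha\ge\epsilon$. For $x\in I$ we have $N(z_x)=8\sqrt p$. Since $n_x\asymp n\sin^3\alpha$, \eqref{eq:Vpoint} gives
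\begin{equation}\label{eq:Vx}
\cV(\delta_{z_x})=\tfrac12\log(2+n_x/\sqrt p)+O(1)\qquad\text{for }|x|<2.
\end{equation}
In particular $\cV(\delta_{z_x})\le C$ if $|x|<2$ and $x\notin I$.

\begin{lemma}\label{lem:sharp}
For $x\in I$ we have $\|\pi\cN(x)+D(z_x)\|_p\le C\sqrt p$.
\end{lemma}

\begin{proof}
Let $\eta=\im z_x=r\sin\alpha/\mu$ and $\zeta=x+i\eta$. Since $r\le\epsilon\le\sin\alpha$, we have $|z_x-\zeta|\le(1-\mu)^2/\mu\le\eta$. Hence $N(\zeta)\le CN(z_x)\le C\sqrt p$. The gradient of $D$ has length $n|s-m|$, so Theorem \ref{thm:local} gives $\|D(z_x)-D(\zeta)\|_p\le C\sqrt p$. For real $\lambda$,
\[
\Big|\Arg(\lambda-\zeta)+\pi\mathbf 1_{\{\lambda\le x\}}+\eta\re\frac1{\lambda-\zeta}\Big|\le C\eta\im\frac1{\lambda-\zeta}.
\]
Therefore $|D(\zeta)+\pi\cN(x)|\le C(|\xi(\zeta)|+N(\zeta))$, and we apply Theorem \ref{thm:local} once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

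For $x\in I$, inequality \eqref{eq:count} follows from Lemma \ref{lem:sharp}, \eqref{eq:Vx} and Proposition \ref{prop:avg} with $\nu=\delta_{z_x}$. If $x\notin I$, let $x_*$ be the endpoint of $I$ closest to $x$. Then $n_{x_*}\le C\sqrt p$, and by monotonicity $|\cN(x)|\le|\cN(x_*)|+2n_{x_*}$. Thus
\begin{equation}\label{eq:outside}
\|\cN(x)\|_p\le C\sqrt p\qquad\text{for }x\notin I,
\end{equation}
which completes the proof of \eqref{eq:count}. The tail bound follows from Chebyshev's inequality with $p=ct^2/\log(2+n_x/t)$, and it is trivial when this number is smaller than $2$.

Now let $H$ be the GOE or the GUE and let $\sqrt p\le cn_x$ with $c$ small. Then $\epsilon\le1/2$, $x\in I$, and $\cV=\cV(\delta_{z_x})$ is as large as we wish. By Lemma \ref{lem:sharp} and Proposition \ref{prop:approx}, it suffices to show that $M=M(z_x)$ satisfies $\|M\|_p\ge c\sqrt{p\cV}$.

We use the notation of the proof of Proposition \ref{prop:avg}, with $W=\sum v_k$ and $N=8\sqrt p$. Given $H_{k-1}$, the variable $d_k$ is the sum of a centred Gaussian quadratic form and an independent Gaussian variable, and $\|T_k\|_{\rm op}/n\le1/N$. Diagonalizing $T_k$, we get
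\[
cs^2v_k\le\log\E_{k-1}e^{sd_k}\le Cs^2v_k\qquad\text{for }|s|\le cN .
\]
Hence $\E\exp(sM-cs^2W)\ge1\ge\E\exp(sM-Cs^2W)$ for such $s$. By \eqref{eq:var}, for every real $y$,
\[
\E e^{yW}\le\exp\big(y\cV+C|y|/N+Cy^2/N^2\big).
\]
Take $s=\sqrt{p/\cV}=N/(8\sqrt{\cV})$. For large $\cV$ the Cauchy--Schwarz inequality gives
\[
\E e^{sM}\ge\big(\E e^{-cs^2W/2}\big)^{-1}\ge e^{c'p},\qquad\E e^{2sM}\le\big(\E e^{16Cs^2W}\big)^{1/2}\le e^{C'p}.
\]
By the Paley--Zygmund inequality, $\p(sM\ge c'p/2)\ge(1-e^{-c'})^2e^{-C'p}$. Therefore $\|M\|_p\ge cp/s=c\sqrt{p\cV}$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\sigma(f)<\infty$. Let $\nu$ and $\nu_I$ be the images under $x\mapsto z_x$ of the measure $f'(x)\,dx$, restricted to $(-2,2)$ and to $I$ respectively. Since $Z_f=-\int f'(x)\cN(x)\,dx$, Lemma \ref{lem:sharp}, \eqref{eq:outside} and Proposition \ref{prop:avg} give
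\[
\|Z_f\|_p\le\frac1\pi\Big\|\int D\,d\nu_I\Big\|_p+C\sqrt p\,\|f'\|_1\le C\sqrt p\,\big(\cV(\nu_I)^{1/2}+\|f'\|_1\big).
\]
By \eqref{eq:Vx} and the triangle inequality, $\cV(\nu-\nu_I)^{1/2}\le C\|f'\|_1$. It remains to prove that $\cV(\nu)\le C\sigma(f)^2$.

By duality, $\cV(\nu)^{1/2}$ is the supremum of $\int u(m(z))\,d\nu(z)$ over finite sums $u(w)=\sum_ju_j\im w^j$ with real coefficients and $\sum_jju_j^2\le1$. Such a function has Dirichlet integral at most $\pi$ on the unit disc.

The function $\mu(\alpha)$ is even and periodic, takes values in $[1/2,1]$, and has Lipschitz constant at most $2$. Hence $w\mapsto\mu(\Arg w)w$ is bi-Lipschitz with absolute constants, and its composition with $u$ has Dirichlet integral at most $C$. The boundary values of this composition form the odd Lipschitz function
\[
u(\mu(\alpha)e^{i\alpha})=\sum_{j\ge1}\tilde u_j\sin(j\alpha),
\]
and the Dirichlet principle gives $\sum_jj\tilde u_j^2\le C$. With $g(\alpha)=f(-2\cos\alpha)$, we conclude that
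\[
\int u(m(z))\,d\nu(z)=\sum_j\tilde u_j\int_0^\pi g'(\alpha)\sin(j\alpha)\,d\alpha=-\sum_jj\tilde u_j\int_0^\pi g(\alpha)\cos(j\alpha)\,d\alpha\le C\sigma(f).
\]
This proves the moment bound. The tail bound follows by Chebyshev's inequality. \qed

\subsection{Proof of Theorem \ref{thm:window}}

For a real measure $\nu$ compactly supported in $\C_+$, let $f_\nu(\lambda)=\int\Arg(\lambda-z)\,d\nu(z)$. Then $Z_{f_\nu}=\int D\,d\nu$. The expansion
\[
\log(2\cos\alpha-z)=-\log m+2\sum_{j\ge1}\frac{(-1)^{j-1}}jm^j\cos(j\alpha)
\]
shows that $\sigma(f_\nu)^2=4\cV(\nu)$.

We claim that $f$ can be approximated by functions $f_\nu$ in the seminorm $\|f'\|_1+\sigma(f)$. On $[-2,2]$ use the Fej\'er means of $f(2\cos\alpha)$, and outside this interval truncate $f'$. This approximates $f$ by a function $g$ whose derivative is bounded and compactly supported. Next take $\nu=\pi^{-1}g'(x)\,dx$ on the line $\im z=\ell$. Then $f_\nu'$ is the Poisson integral of $g'$, which converges to $g'$ in $L^1$ and $L^2$ as $\ell\to0$. Since $\sigma(f_\nu-g)\le C\|f_\nu'-g'\|_2$, the claim follows.

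Choose $\nu$, independently of $n$, such that $\|(f-f_\nu)'\|_1+\sigma(f-f_\nu)\le\sigma(f)$. Then $\cV(\nu)\le\sigma(f)^2$, and $N(z)\ge c_\nu n$ on the support of $\nu$. Apply Theorem \ref{thm:main} to $f-f_\nu$ and Proposition \ref{prop:avg} to $\nu$. For $p\ge2$ with $\sqrt p\le c'_fn$, where $c'_f$ is small enough, we obtain
\[
\|Z_f-\E Z_f\|_p\le2\Big\|Z_f-\int R\,d\nu\Big\|_p\le C\sqrt p\,\sigma(f).
\]
Chebyshev's inequality with $p=ct^2/\sigma(f)^2$ ends the proof. \qed

\subsection{Application: rigidity of eigenvalues}

Define $\gamma_k$ by $nF(\gamma_k)=k-1/2$, and let $\hat k=\min(k,n+1-k)$.

\begin{cor}\label{cor:rigidity}
For every Wigner matrix and $x\in\R$ we have $\E\cN(x)^2\le C\log(2+n_x)$. For $0<t\le\hat k$,
\[
\p\big(|\lambda_k-\gamma_k|\ge t\,n^{-2/3}\hat k^{-1/3}\big)\le2\exp\Big(-\frac{ct^2}{\log(2+\hat k/t)}\Big).
\]
For $t\ge C\log(n+1)$,
\[
\p\big(\sup_x|\cN(x)|\ge t\big)\le2\exp\Big(-\frac{ct^2}{\log(2+n/t)}\Big).
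\]
\end{cor}

\begin{proof}
The first assertion is \eqref{eq:count} with $p=2$.

For the second, let $x_\pm=\gamma_k\pm\frac12tn^{-2/3}\hat k^{-1/3}$. The square root behaviour of the density of $\rho$ gives $n|F(x_\pm)-F(\gamma_k)|\ge ct$ and $n_{x_\pm}\le C\hat k$. So the event in question implies $|\cN(x_+)|\ge ct$ or $|\cN(x_-)|\ge ct$, and Theorem \ref{thm:count} applies.

For the third, divide $[-2,2]$ by at most $2+2n/t$ points, including the endpoints, into intervals of $\rho$-measure at most $t/(2n)$. By monotonicity, $\sup|\cN|\ge t$ implies $|\cN|\ge t/2$ at one of these points. For $t\ge C\log(n+1)$ the number of points is absorbed into the exponent.
\end{proof}

\section{Appendix}

\subsection{Quadratic forms}

The following is the moment form of the Hanson--Wright inequality \cite{RV}; it also follows from \cite[Theorem 1.4]{AW} with $D=2$. The complex case reduces to the real one by separating real and imaginary parts.

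\begin{lemma}\label{lem:HW}
Let $h$ be a vector formed by distinct off-diagonal entries of one column of a Wigner matrix of size $n$, and let $A$ be a deterministic complex matrix. Then for all $l\ge2$,
\[
\|h^*Ah-n^{-1}\Tr A\|_l\le\frac Cn\big(\sqrt l\,\|A\|_{\rm HS}+l\,\|A\|_{\rm op}\big).
\]
\end{lemma}

We also use the bound $\|H_{kk}\|_l\le C\sqrt{l/n}$, which follows from the sub-Gaussian assumption.

\begin{lemma}\label{lem:min}
If $W$ is of type $(v,b)$, then $\min(|W|,|W|^2)$ is of type $(0,C(v+b))$.
\end{lemma}

\begin{proof}
For $l\ge2$, with conditional probability at least $1-e^{-l}$ we have $|W|\le e\sqrt{lv}+elb$. For $x,y\ge0$ we have $\min(x+y,(x+y)^2)\le4x^2+2y$. So on this event $\min(|W|,|W|^2)\le Cl(v+b)$, and it remains to integrate the tail.
\end{proof}

\subsection{A martingale inequality}

\begin{lemma}\label{lem:mart}
Let $d_k$ be a function of $H_k$ of type $(v_k,b_k)$ with $\E_{k-1}d_k=0$, for $k\le n$. Then for $p\ge2$,
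\[
\Big\|\max_j\Big|\sum_{k\le j}d_k\Big|\Big\|_p\le C\sqrt p\,\Big(\Big\|\sum_kv_k\Big\|_{p/2}+\sum_k\|b_k\|_p^2\Big)^{1/2}+Cp\max_k\|b_k\|_p .
\]
\end{lemma}

\begin{proof}
We may assume that the $d_k$ are real. By Doob's inequality it suffices to bound $\|\sum d_k\|_p$. Let $d_k'$ be obtained from $d_k$ by replacing the last column of $H_k$ with the corresponding column of an independent copy of $H$. Hitczenko's decoupling inequality \cite{Hit} states that $\|\sum d_k\|_p\le C\|\sum d_k'\|_p$, with an absolute constant independent of $p$.

Given $H$, the $d_k'$ are independent and centred. Expanding the exponential gives
\[
\E(e^{sd_k'}\mid H)\le\exp\big(Cs^2(v_k+b_k^2)\big)\qquad\text{for }|s|b_k\le c.
\]
By Bernstein's argument, the conditional $L^p$ norm of $\sum d_k'$ is at most
\[
C\sqrt p\,\Big(\sum_k(v_k+b_k^2)\Big)^{1/2}+Cp\max_kb_k .
\]
Finally, let $x=(\|b_k\|_p)_{k\le n}$. Then
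\[
\|\max_kb_k\|_p\le|x|_p\le|x|_2^{2/p}|x|_\infty^{1-2/p}\le2\big(p^{-1/2}|x|_2+|x|_\infty\big),
\]
and the lemma follows by taking $L^p$ norms.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} R. Adamczak and P. Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields} 162, 2015. arXiv:1304.1826.
\bibitem{BGK} F. Benaych-Georges and A. Knowles. Lectures on the local semicircle law for Wigner matrices. arXiv:1601.04055.
\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"\i. Spectrum of non-Hermitian heavy tailed random matrices. \emph{Comm. Math. Phys.} 307, 2011.
\bibitem{Bor} A. Borodin. CLT for spectra of submatrices of Wigner random matrices. \emph{Mosc. Math. J.} 14, 2014.
\bibitem{Bou} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. \emph{Geom. Funct. Anal.} 35, 2025.
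\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.
\bibitem{CMS} C. Cacciapuoti, A. Maltsev and B. Schlein. Bounds for the Stieltjes transform and the density of states of Wigner matrices. \emph{Probab. Theory Related Fields} 163, 2015.
\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau. Local semicircle law and complete delocalization for Wigner random matrices. \emph{Comm. Math. Phys.} 287, 2009.
\bibitem{ES} L. Erd\H os and D. Schr\"oder. Fluctuations of rectangular Young diagrams of interlacing Wigner eigenvalues. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{EYY} L. Erd\H os, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{GNTT} F. G\"otze, A. Naumov, A. Tikhomirov and D. Timushev. On the local semicircular law for Wigner ensembles. \emph{Bernoulli} 24, 2018.
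\bibitem{GZ} A. Guionnet and O. Zeitouni. Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} 5, 2000.
\bibitem{GL} A. Guntuboyina and H. Leeb. Concentration of the spectral measure of large Wishart matrices with dependent entries. \emph{Electron. Commun. Probab.} 14, 2009.
\bibitem{Hit} P. Hitczenko. On a domination of sums of random variables by sums of conditionally independent ones. \emph{Ann. Probab.} 22, 1994.
\bibitem{HL} J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175, 2019.
\bibitem{Joh} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.
\bibitem{LS} B. Landon and P. Sosoe. Almost-optimal bulk regularity conditions in the CLT for Wigner matrices. arXiv:2204.03419.
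\bibitem{LP} A. Lytova and L. Pastur. Central limit theorem for linear eigenvalue statistics of random matrices with independent entries. \emph{Ann. Probab.} 37, 2009.
\bibitem{Pas} L. Pastur. On the spectrum of random matrices. \emph{Theoret. and Math. Phys.} 10, 1972.
\bibitem{RV} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. \emph{Electron. Commun. Probab.} 18, 2013.
\bibitem{SW} P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.
\bibitem{TV} T. Tao and V. Vu. Random matrices: sharp concentration of eigenvalues. \emph{Random Matrices Theory Appl.} 2, 2013.
\end{thebibliography}

\end{document}
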